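\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
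\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sst}{\mathrm{ss}}

\title{Shuffle and Delta positivity for all root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schur coefficients of $\nabla e_n$ and of the Delta Conjecture function $\Delta'_{e_{k-1}}e_n$ are constant terms attached to representations of $\SL_k$. These constant terms make sense for every simple group, where they are two-parameter analogues of Kostant's generalized exponents. We prove that in all types they have nonnegative coefficients, and are in fact characters of $\GL_2$. We realize them in the cohomology of varieties of semistable bundles on an elliptic curve, with $q$ and $t$ the two eigenvalues of Frobenius. We also show that they give the bigraded character of a Cohen--Macaulay ring of functions on pairs of commuting nilpotent elements.
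\end{abstract}

\section{Introduction}

In this paper, we extend the positivity in the Shuffle and Delta Theorems from type $A$ to every simple Lie type, and we give it a geometric and a module-theoretic interpretation. The starting point is the work of Gillespie, Gorsky and Griffin \cite{GGG1,GGG2}, whose skewing formula lets one read the Delta Conjecture as a statement about all representations of a single group $\SL_k$.

To a representation $V$ of highest weight $\lambda$ we attach two polynomials. The table lists their realizations, which are explained below.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Algebra & For $\SL_k$ & Geometry & Module (for $\lambda$ in the root lattice)\\ \hline
$m_V(q,t)$ & Shuffle, Delta & $\bH(\widetilde X_\lambda)^{\sgn}$ & the ring $\cA$\\ \hline
$m^+_V(q,t)$ & Rational Shuffle & $\bH(X_\lambda)$ & its canonical module\\ \hline
\end{tabular}
\end{center}

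\subsection{Shuffle and Delta Theorems}
Let $G$ be a simply connected simple complex group of rank $r$, with Weyl group $W$, weight lattice $\Lambda$, root lattice $Q$, positive roots $\Phi_+$ and simple roots $\alpha_1,\dots,\alpha_r$. We write $\beta=\sum c_i(\beta)\alpha_i$ and $\hgt\beta=\sum c_i(\beta)$ for $\beta\in\Lambda$, and we let $Q_+=\sum\mathbb Z_{\ge0}\alpha_i$. Put
\[
\Omega(z)=\prod_{\alpha\in\Phi_+}\frac{(1-z^\alpha)(1-qt\,z^\alpha)}{(1-q\,z^\alpha)(1-t\,z^\alpha)} .
\]

\begin{defn}
For a representation $V$ of $G$ with character $\chi_V$, and for $\mu\in\Lambda$, let
\[
m_V^\mu(q,t)=\CT\left[\frac{\chi_V(z^{-1})\,z^\mu\,\Omega(z)}{\prod_{i=1}^r(1-qt\,z^{\alpha_i})}\right]\in\mathbb Z[q,t],
\]
where $\CT$ is the constant term and denominators are expanded in the $z^{\alpha_i}$. Set $m_V=m_V^0$. If $V=V_\lambda$ is irreducible, let $\mu_\lambda$ be the element of $\lambda+Q$ with all $c_i\in(0,1]$, and set $m_V^+=m_V^{\mu_\lambda}$.
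\end{defn}

For $G=\SL_k$ this is the kernel in Negu\c t's formula for elliptic Hall algebra operators \cite{Negut}. In the form given in \cite{BHMPS}, that formula says that the Schur coefficients of $\omega(E_{K,k}\cdot1)$ are the $m_{V_\nu}$ when $k$ divides $K$, and the $m^+_{V_\nu}$ when $\gcd(K,k)=1$. Here $\nu$ runs over partitions of $K$ with at most $k$ parts, and $E_{k,k}\cdot 1=\nabla e_k$. The skewing formula of \cite{GGG1} states that
\[
\omega\Delta'_{e_{k-1}}e_n=s^\perp_{(n-k)^{k-1}}\,\omega(E_{k(n-k+1),k}\cdot1).
\]
Since $V_{(n-k)^{k-1}}=\Sym^{n-k}(\bC^k)^*$, it becomes
\begin{equation}\label{eq:delta}
\omega\Delta'_{e_{k-1}}e_n=\sum_{\nu\vdash n,\ \ell(\nu)\le k} m_{V_\nu\otimes\Sym^{n-k}(\bC^k)^*}(q,t)\,s_\nu .
\end{equation}

In type $A$, positivity of these coefficients follows from the Shuffle, Rational Shuffle and Delta Theorems \cite{CM,Mellit,DM,BHMPS2} and the Schur positivity of LLT polynomials. Hikita \cite{Hikita} realized $\nabla e_n$ in an affine Springer fiber, and \cite{GGG2} did so for $\Delta'_{e_{k-1}}e_n$. Non-coprime slopes have since been treated by Kim and Oh \cite{KO} and by Boixeda Alvarez, Hameister and Ma \cite{BHM}. Vanishing theorems behind special cases are due to Haiman \cite{Haiman} and Ma \cite{Ma}. All of these works concern type $A$.

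\subsection{Other root systems}
Two specializations are classical for every $G$. At $t=0$, the polynomial $m^\mu_V$ is Lusztig's $q$-analogue of weight multiplicity \cite{Lusztig}. In particular, $m_V(q,0)$ is the graded multiplicity of $V$ in the functions on the nilpotent cone \cite{Kostant,Hesselink}. At $t=1$ we have $\Omega=1$, so
\begin{equation}\label{eq:t=1}
m_V^\mu(q,1)=\sum_{\beta\in Q_+}q^{\hgt\beta}\dim V[\mu+\beta],
\end{equation}
where $V[\cdot]$ denotes a weight space. The height plays the role of the area statistic.

Call a polynomial \textbf{$\GL_2$-positive} if it is a nonnegative integer combination of the Schur polynomials $s_{a,b}(q,t)=\sum_{i=b}^{a}q^it^{a+b-i}$, where $a\ge b\ge0$. Such a polynomial lies in $\mathbb N[q,t]$, and each of its homogeneous parts is symmetric and unimodal. Our main result is the following.

\begin{thm}\label{thm:pos}
For every simply connected simple group $G$ and every irreducible representation $V$, the polynomials $m_V(q,t)$ and $m_V^+(q,t)$ are $\GL_2$-positive.
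\end{thm}

We know of no earlier positivity theorem for these polynomials outside type $A$.

\begin{example}
Let $G=\mathrm{Spin}_5$. The adjoint representation has $m_V=s_1+s_3$ and $m_V^+=s_1$. The $14$-dimensional representation has $m_V=s_2+s_4$ and $m_V^+=s_2$. The $16$-dimensional one has $m_V=0$ and $m_V^+=s_1+s_2$.
\end{example}

\subsection{Bundles on an elliptic curve}
Let $E$ be the curve $y^2=x(x-1)(x-\tau)$ over $\Bbbk=\bQ(\tau)$. Let $\Gamma$ be the absolute Galois group of $\Bbbk$, and let $U=H_1(E_{\bar\Bbbk},\overline{\bQ}_\ell)$. The image of $\Gamma$ in $\GL(U)$ is Zariski dense. A symmetric Laurent polynomial $p(q,t)$ defines a virtual representation $p(U)$ of $\Gamma$, with $qt$ giving the Tate twist.

Let $H$ be the adjoint group Langlands dual to $G$. In Section~\ref{sec:whit} we define an affine space $A_\lambda$ of $H$-bundles on $E$ with a function $f$. We let $X_\lambda\subset A_\lambda$ be the semistable locus. For $\lambda\in Q$, we let $\widetilde X_\lambda\to X_\lambda$ parametrize Borel reductions of degree zero. For either variety, $\bH$ denotes the cohomology of the specialization map between the fibers of $f$ over $0$ and $1$.

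\begin{thm}\label{thm:geom}
Let $V=V_\lambda$.
\begin{enumerate}
\item[(a)] $\bH(X_\lambda)$ is concentrated in one degree, and its semisimplification is a Tate twist of $m_V^+(U)$.
\item[(b)] For $\lambda\in Q$, the group $W$ acts on $\bH(\widetilde X_\lambda)$. The sign component is concentrated in one degree, and its semisimplification is a Tate twist of $m_V(U)$.
\end{enumerate}
\end{thm}

In the affine Springer fibers of \cite{GGG2}, $q$ records homological degree and $t$ records connected components. Here they are the two Frobenius eigenvalues of $E$, so their symmetry is built in. In type $A$, this reading of $q$ and $t$, and the link between $\Omega$, Eisenstein series and commuting varieties, is due to Burban, Schiffmann and Vasserot \cite{BS,SV}. It gives identities of virtual characters. What we add is the absence of cancellation.

The reason for it is simple. The locus of unstable bundles on $E$ is cut out by as many equations as its codimension, so its constant sheaf is perverse. Whittaker coefficients are exact by a theorem of F\ae rgeman and Raskin \cite{FR}. This gives (a). Part (b) follows by a duality on the commuting variety.

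\subsection{Commuting pairs}
Let $\ft\subset\fg$ be a Cartan subalgebra of $\mathrm{Lie}\,G$. Let $R=\bC[\ft\times\ft]$, and let $\fm\subset R$ be the ideal of the origin. The \textbf{isospectral commuting variety} parametrizes commuting pairs in $\fg$ together with a compatible point of $\ft\times\ft$. Let $\cR$ be the coordinate ring of its normalization \cite{Ginzburg}. This is a bigraded $R$-algebra with an action of $G\times W$. Put
\[
\cA=(\cR/\fm\cR)^W .
\]
Sempliner and Yang \cite{SY} recently proved that the commuting scheme is normal. So $\operatorname{Spec}\cA$ is a closed subscheme of $\fg\times\fg$ supported on the commuting nilpotent pairs. We do not use their result.

\begin{thm}\label{thm:module}
For every $G$ the following hold.
\begin{enumerate}
\item[(a)] $\Tor_i^R(\cR,\bC)^W=0$ for $i\ne0$, and $\Tor_i^R(\cR,\bC)^{\sgn}=0$ for $i\neq r$.
\item[(b)] The ring $\cA$ is Cohen--Macaulay, with canonical module $\Tor_r^R(\cR,\bC)^{\sgn}$.
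\item[(c)] For $\lambda\in Q$, the bigraded multiplicity of $V=V_\lambda$ is $m_V(q,t)$ in $\cA$, and $(qt)^rm_V^+(q,t)$ in $\Tor_r^R(\cR,\bC)^{\sgn}$.
\end{enumerate}
\end{thm}

This is a two-variable form of the theorems of Kostant and Hesselink. Kostant showed that $V$ occurs $\dim V[0]$ times in the functions on the nilpotent cone. By \eqref{eq:t=1}, it occurs $\sum_{\beta\in Q_+}\dim V[\beta]$ times in $\cA$. For $G=\SL_k$, formula \eqref{eq:delta} and Schur--Weyl duality identify $\omega\Delta'_{e_{k-1}}e_n$ with the bigraded Frobenius character of $\Hom_{G}\big((\bC^k)^{\otimes n}\otimes\Sym^{n-k}(\bC^k)^*,\cA\big)$.

\subsection{Organization of the paper}
Section~\ref{sec:background} defines our varieties and states the results that we quote. Section~\ref{sec:unstable} studies the unstable locus. In Section~\ref{sec:count} we count points and prove Theorem~\ref{thm:geom}(a). Section~\ref{sec:pairs} contains the remaining proofs. Only that section uses the Langlands functor, through its compatibility with Eisenstein series. We never use that it is an equivalence.

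\subsection{Future directions}
We do not obtain an analogue of the dinv statistic, and we do not compare $\widetilde X_\lambda$ directly with the affine $\Delta$-Springer fibers of \cite{GGG2}.

\begin{problem}
Find a statistic on the crystal elements of $V$ with weight in $Q_+$ which refines \eqref{eq:t=1} to $m_V(q,t)$.
\end{problem}

\begin{problem}
For $\lambda\notin Q$, decide whether $m_V^\mu$ is $\GL_2$-positive when $\mu\in\lambda+Q$ has all $c_i\in[0,1)$.
\end{problem}

\section{Notation and Background}\label{sec:background}

We fix an embedding $\bar\Bbbk\subset\bC$ and an isomorphism $\overline{\bQ}_\ell\cong\bC$. Over $\bC$, we pass freely between $\ell$-adic sheaves, analytic sheaves and regular holonomic $D$-modules.

\subsection{Principal bundles}
Let $T\subset B=TN$ be a maximal torus and a Borel subgroup of the split group $H$. Then $\Lambda$ is the cocharacter lattice of $T$, and the $\alpha_i$ are the simple coroots. A $T$-bundle has degree $\beta\in\Lambda$ if the line bundle of each character $a$ has degree $\langle a,\beta\rangle$.

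For $I\subset[r]$, let $P_I$ be the standard parabolic subgroup whose Levi factor has simple coroots $\alpha_i$, $i\in I$. A $P_I$-bundle has a degree $\beta\in\Lambda/\sum_{i\in I}\mathbb Z\alpha_i$, so $c_i(\beta)$ is defined for $i\notin I$. Let $\Bun_I^\beta$ be the stack of such bundles on $E$. Let $\Bun_I^{\beta,\sst}$ be the open part where the Levi bundle is semistable. We write $p$ for the maps from these stacks to $\Bun_H$.

The components $\Bun_H^\delta$, for $\delta\in\Lambda/Q$, are smooth of dimension zero. A bundle is unstable if and only if, for some $i$, it has a reduction to $P_{[r]\setminus\{i\}}$ with $c_i>0$. Over $\bC$, this is equivalent to instability of its adjoint bundle. Every bundle has a unique canonical reduction, which is rational over any perfect base field \cite{Behrend}. We write $j$ for the inclusion of the semistable locus.

\subsection{Whittaker coefficients}\label{sec:whit}
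Let $o\in E$ be the origin, and let $\lambda$ be dominant. Let $A_\lambda$ classify $B$-bundles with induced $T$-bundle $\cO(-\lambda o)$, together with a trivialization at $o$ lifting a fixed one of that $T$-bundle. This is an iterated torsor under the spaces $H^1(E,\cO(-(\langle a,\lambda\rangle+1)o))$, for $a$ a positive root of $H$. Hence it is an affine space.

Each simple root $a$ gives a map $A_\lambda\to H^1(E,\cO(-\langle a,\lambda\rangle o))\to H^1(E,\cO)\cong\mathbb A^1$. We let $f$ be the sum of these maps. The half-sum of positive coroots defines a $\mathbb G_m$-action on $A_\lambda$. It scales $f$ with weight one and preserves the map $\pi:A_\lambda\to\Bun_H$. We set
\[
X_\lambda=\pi^{-1}(\Bun_H^{\sst}),\qquad X^I_\lambda=A_\lambda\times_{\Bun_H}\Bun_I^{0,\sst},\qquad \widetilde X_\lambda=X_\lambda^\emptyset ,
\]
the last two for $\lambda\in Q$ only.

Let $\cK$ be the derived direct image of the constant sheaf under $\mathbb A^1\setminus\{1\}\hookrightarrow\mathbb A^1$. For $Y$ one of these varieties, and for a complex $\cF$ on $\Bun_H$, define
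\[
\bH(Y)=H_c^*(Y_{\bar\Bbbk},f^*\cK),\qquad \bH_\lambda(\cF)=H_c^*(A_{\lambda,\bar\Bbbk},\pi^*\cF\otimes f^*\cK).
\]
Thus $\bH(X_\lambda)=\bH_\lambda(j_!\bC)$ and $\bH(X_\lambda^I)=\bH_\lambda(p_!\bC)$. Since $f$ is an affine space fibration and $H_c^*(\mathbb A^1,\cK)=0$, we have $\bH_\lambda(\bC)=0$.

Let $\Wh_\lambda(\cF)$ be the first Whittaker coefficient of the Hecke transform of $\cF$ by $V_\lambda$ at $o$. A covector on $\Bun_H$ at $\cE$ is a section of $\ad\cE$, and we call the covector \textbf{nilpotent} if that section is.

\begin{thm}[{\cite[Theorems D and E]{FR}}]\label{thm:FR}
On complexes with nilpotent singular support, $\Wh_\lambda$ commutes with Verdier duality and sends perverse sheaves to complexes concentrated in degree zero.
\end{thm}

By the geometric Casselman--Shalika formula \cite{FGV}, $\Wh_\lambda$ is, up to shift, cohomology on $A_\lambda$ twisted by the exponential of $f$. By Theorem~\ref{thm:FR} we may use compact supports. For a $\mathbb G_m$-equivariant complex $C$ on $\mathbb A^1$, twisting by the exponential and twisting by $\cK$ both compute the fiber of the specialization map $C_0\to C_1$; compare \cite{NT}. Therefore, on complexes with nilpotent singular support,
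\begin{equation}\label{eq:compare}
\bH_\lambda\cong\Wh_\lambda\quad\text{up to a shift depending only on }\lambda .
\end{equation}

\subsection{Elliptic Springer theory}
The map $\Bun_\emptyset^0\to\Bun_H^{0,\sst}$ is proper, small and generically a $W$-cover \cite{BZN,Fratila}. For a local system $\cL$ on the abelian variety $\Lambda\otimes\mathrm{Pic}^0E$, let $\Eis\,\cL$ be the $p_!$-image of its pullback to $\Bun^0_\emptyset$. Smallness gives \textbf{Springer isomorphisms} $\Eis\,\cL\cong\Eis(w_*\cL)$, natural in $\cL$.

In particular, $W$ acts on $\Eis\,\bC$, and hence on $\bH(\widetilde X_\lambda)$, commuting with $\Gamma$. The maps $\Bun_I^{0,\sst}\to\Bun_H^{0,\sst}$ are then small as well, with generic fiber $W/W_I$. So the $W_I$-invariant part of $\Eis\,\bC$ is the direct image of the constant sheaf on $\Bun_I^{0,\sst}$. The $W$-invariant part is $j_!\bC$. Solomon's identity $\sgn=\sum_I(-1)^{|I|}\mathrm{Ind}_{W_I}^W1$ gives the following equality of virtual representations of $\Gamma$:
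\begin{equation}\label{eq:solomon}
[\bH(\widetilde X_\lambda)^{\sgn}]=\sum_{I\subset[r]}(-1)^{|I|}[\bH(X^I_\lambda)] .
\end{equation}

\subsection{The isospectral commuting variety}
Let $T_G\subset B_G$ be a maximal torus and a Borel subgroup of $G$, with Lie algebras $\ft\subset\fb$. Write $\cR_V=\Hom_G(V,\cR)$.

\begin{thm}[{\cite{Ginzburg}}]\label{thm:Ginz}
\begin{enumerate}
\item[(a)] $\cR$ is a Cohen--Macaulay domain of dimension $\dim G+r$, and $\cR^G=R$.
\item[(b)] If $\omega$ is the canonical module of $\cR^W$, then $\Hom_{\cR^W}(\cR,\omega)\cong\cR\otimes\sgn$ as a $W$-module.
\item[(c)] The derived global sections of $G\times_{B_G}\{(x,y)\in\fb^2:[x,y]=0\}$ are $\cR$, placed in degree zero. Here the equation is imposed in $[\fb,\fb]$, in the derived sense.
\item[(d)] The bigraded Hilbert series of $\cR_V$ is $(1-q)^{-r}(1-t)^{-r}\,\CT[\chi_V(z^{-1})\Omega(z)]$.
\end{enumerate}
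\end{thm}

The natural map from $G/T_G\times\ft^2$ to the isospectral variety is an isomorphism over the locus of pairs in $\ft^2$ that are not both killed by any root. The complement of this locus has codimension two. Hence we have an inclusion
\begin{equation}\label{eq:hull}
\cR_V\subset R\otimes V_0,\qquad V_0=\Hom_G(V,\bC[G/T_G]).
\end{equation}
The right side is the reflexive hull of the left, and the quotient is killed by a power of $\prod_\alpha\alpha(y)$. We also use that the variety of commuting nilpotent pairs has dimension $\dim G$ \cite{Premet}.

\subsection{The Langlands functor}
Let $\LS_G$ be the derived stack of de Rham $G$-local systems on $E$. Consider the maps $\mathrm{pr}:\LS_{B_G}\to\LS_{T_G}$ and $\mathrm{ind}:\LS_{B_G}\to\LS_G$.

\begin{thm}[\cite{GR,CCF}]\label{thm:GLC}
There is a triangulated functor $\bL$ from $D$-modules on $\Bun_H$ to quasi-coherent complexes on $\LS_G$ with the following properties.
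\begin{enumerate}
\item[(a)] $\Wh_\lambda(\cF)\cong R\Gamma(\LS_G,\bL\cF\otimes V_\lambda^*)$, where $V_\lambda^*$ is viewed as a vector bundle by evaluation at $o$.
\item[(b)] Up to shift, $\bL\circ\Eis\cong\mathrm{ind}_*\,\mathrm{pr}^*\circ\bL_T$, where $\bL_T$ is the Fourier--Mukai--Laumon transform.
\end{enumerate}
\end{thm}

The usual twist by the canonical bundle is trivial on $E$. Other sign conventions differ by the Chevalley involution, which does not affect our statements.

\section{The unstable locus}\label{sec:unstable}

In this section we work over $\bC$ and fix $\delta\in\Lambda/Q$. Let $Z\subset\Bun_H^\delta$ be the unstable locus. Let $I_\delta$ be the set of $i$ such that $c_i$ is not integral on $\delta$, and put $r_\delta=r-|I_\delta|$. The geometry of the first two subsections goes back to Friedman and Morgan \cite{FM} and to Helmke and Slodowy \cite{HS}; see also \cite{Davis}. We give short direct proofs of what we need.

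\subsection{Codimension}

\begin{lem}\label{lem:codim}
The locus $Z$ has codimension at least $r_\delta+1$.
\end{lem}

\begin{proof}
Let $P=P_{[r]\setminus\{i\}}$, and let $\iota_i=\sum\langle a,\alpha_i\rangle$, summed over the roots $a$ of its unipotent radical. By Riemann--Roch, the stack of $P$-bundles of degree $\beta$ has dimension $-c_i(\beta)\iota_i$. The images of those with $c_i>0$ cover $Z$. It therefore suffices to show that the integer $c_i\iota_i$ is at least $r_\delta+1$ whenever $c_i>0$.

We have $\iota_i=2-\sum\langle a,\alpha_i\rangle$, now summed over the positive roots of the Levi factor. Every pairing in this sum is nonpositive. For each node $l\ne i$, add up the simple roots on the path from $l$ to $i$, omitting $i$. The result is a root with negative pairing. Thus $\iota_i\ge r+1$, which settles the case $i\notin I_\delta$.

For $i\in I_\delta$ we use the following table. It lists all $\delta\ne0$ by the type of $H$, in Bourbaki's numbering.
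\begin{center}
\begin{tabular}{|l|l|c|l|}
\hline
$H$ & $I_\delta$ & $r_\delta$ & bounds\\ \hline
$A_{n-1}$, $g=\gcd(\delta,n)$ & $i$ not divisible by $n/g$ & $g-1$ & $c_i\ge g/n$, $\iota_i=n$\\
$B_r$ & $r$ & $r-1$ & $c_i\ge\frac12$, $\iota_i=2r$\\
$C_r$ & odd $i$ & $\lfloor r/2\rfloor$ & $c_i\ge\frac12$\\
$D_r$ & $r-1,r$ & $r-2$ & $c_i\ge\frac12$, $\iota_i=2r-2$\\
$D_r$, $r$ even & odd $i\le r-3$; one of $r-1,r$ & $r/2$ & $c_i\ge\frac12$\\
$D_r$, $r$ odd & odd $i\le r-2$ & $(r-3)/2$ & $c_i\ge\frac12$\\
 & and $r-1,r$ & & $c_i\ge\frac14$, $\iota_i=2r-2$\\
$E_6$ & $1,3,5,6$ & $2$ & $c_i\ge\frac13$\\
$E_7$ & $2,5,7$ & $4$ & $c_i\ge\frac12$, $\iota_i=14,10,18$\\ \hline
\end{tabular}
\end{center}
In each row the inequality follows from the listed bounds, from $\iota_i\ge r+1$, and from the integrality of $c_i\iota_i$.
\end{proof}

\subsection{Equations}

\begin{lem}\label{lem:generic}
There is a semistable bundle $\cE\in\Bun^\delta_H$ with $h^1(\ad\cE)=r_\delta$.
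\end{lem}

\begin{proof}
Let $L$ be the Levi factor of $P_{I_\delta}$. By the table, its adjoint group is a product of groups $\mathrm{PGL}_m$. Choose $\beta\in\delta$ in the rational span of the $\alpha_i$, $i\in I_\delta$. None of these coordinates of $\beta$ is integral, so its degree in each factor is prime to $m$.

By Atiyah's classification \cite{Atiyah}, there is an $L$-bundle of degree $\beta$ that is stable in each factor. The sections of its adjoint bundle form the center of $\mathrm{Lie}\,L$, which has dimension $r_\delta$. The bundle associated with $\mathrm{Lie}\,H/\mathrm{Lie}\,L$ is a sum of semistable bundles of degree zero, on which the connected center of $L$ acts by nontrivial characters. After a twist by a general degree zero bundle for this center, they have no sections. The induced $H$-bundle is semistable and has $h^1=h^0=r_\delta$.
\end{proof}

\begin{prop}\label{prop:perverse}
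Locally, $Z$ is the zero set of $r_\delta+1$ functions. The sheaf $\bC_Z[\dim Z]$ is perverse.
\end{prop}

\begin{proof}
Let $S\to\Bun_H^\delta$ be a smooth chart, and let $n=\dim H$. The determinant of cohomology of $\ad\cE_s\otimes\cL$ is a line bundle on $S\times\mathrm{Pic}^0E$. It has a canonical section $\theta$, which vanishes exactly where $H^0(\ad\cE_s\otimes\cL)\ne0$.

If $\cE_s$ is unstable, then $\ad\cE_s$ has a subbundle of positive degree, and $\theta(s,\cdot)$ vanishes identically. If $\cE_s$ is semistable, then $\ad\cE_s$ is an iterated extension of degree zero line bundles with trivial product. In that case the divisor of $\theta(s,\cdot)$ is linearly equivalent to $n[0]$. By the seesaw principle, after shrinking $S$ we may view $\theta$ as a morphism
\[
\theta:S\to H^0(\mathrm{Pic}^0E,\cO(n[0])),\qquad \theta^{-1}(0)=Z\times_{\Bun_H}S .
\]

The projectivization of $\theta$ factors through $\Bun_H^{\delta,\sst}$, so its differential factors through $H^1(\ad\cE_s)$. By Lemma~\ref{lem:generic} and semicontinuity, the closure of its image has dimension at most $r_\delta$. Choose $r_\delta+1$ linear forms with no common zero on this projective variety. Their composites with $\theta$ cut out $Z$.

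By Lemma~\ref{lem:codim}, $Z$ is a set-theoretic complete intersection. The complex $\bC_Z[\dim Z]$ lies in perverse degrees $\le0$ for reasons of dimension. It lies in degrees $\ge0$ by Artin vanishing \cite[\S4.1]{BBD}, applied to one equation at a time.
\end{proof}

\subsection{Singular support}
The next lemma is a form of the known fact that Eisenstein series have nilpotent singular support.

\begin{lem}\label{lem:nilp}
The complexes $j_!\bC$, $\bC_Z$ and $\Eis\,\cL$, for unipotent $\cL$, have nilpotent singular support.
\end{lem}

\begin{proof}
We first treat the direct image $p_!\bC$ from the whole of $\Bun_I^\beta$. Write $P=P_I$. The stack $\Bun_I^\beta$ is open in Drinfeld's compactification \cite{BG}, which is proper over $\Bun_H$. Every point of the compactification is a genuine $P$-reduction away from finitely many points of $E$.

Let $g$ be a holomorphic function on a chart of $\Bun_H$ whose differential at $\cE$ is a non-nilpotent section $\varphi$ of $\ad\cE$. Take a point $y$ of the compactification over $\cE$, and a point $x\in E$ at which $y$ is a genuine reduction. Since $\varphi(x)$ is not nilpotent, it pairs nontrivially with some $\eta\in\mathrm{Lie}\,P$.

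Let $\xi$ be a local coordinate at $x$, and reglue the bundle along a small circle around $x$ by $\exp(u\eta/\xi)$. As $u$ varies, this gives a family of local automorphisms of a chart of the compactification near $y$, preserving the open part. The derivative of $g$ along the family is $\pm\langle\varphi(x),\eta\rangle\neq0$. So the chart and its open part are locally products along $g$, and the vanishing cycles of $g$ at $y$ are zero. By proper base change, $p_!\bC$ has no vanishing cycles for $g$ at $\cE$. Non-nilpotence is an open condition, so the singular support is nilpotent by \cite[Proposition 8.6.4]{KS}.

Now stratify $\Bun_I^\beta$ by the canonical reduction of the Levi bundle. Locally on $\Bun_H$, there are finitely many strata. They are $\Bun_I^{\beta,\sst}$ and stacks $\Bun_J^{\beta',\sst}$ with $J\subsetneq I$. By induction on $|I|$, the direct image from $\Bun_I^{\beta,\sst}$ has nilpotent singular support. The case $I=[r]$ gives $j_!\bC$, and hence $\bC_Z$. Finally, $\Eis\,\cL$ is an iterated extension of copies of $\Eis\,\bC$.
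\end{proof}

\begin{cor}\label{cor:conc}
On $\Bun_H^\delta$, the complex $\Wh_\lambda(j_!\bC)$ is concentrated in one degree, which does not depend on $\lambda$.
\end{cor}

\begin{proof}
Since $\Wh_\lambda(\bC)=0$, the triangle $j_!\bC\to\bC\to\bC_Z$ gives $\Wh_\lambda(j_!\bC)\cong\Wh_\lambda(\bC_Z)[-1]$. Now apply Proposition~\ref{prop:perverse}, Lemma~\ref{lem:nilp} and Theorem~\ref{thm:FR}.
\end{proof}

\section{Counting points}\label{sec:count}

\subsection{Eisenstein series}
Specialize $E$ to a finite field $\bF$ of large characteristic. Let $q,t$ be the eigenvalues of the geometric Frobenius on $H_1(E)$. Then $qt=|\bF|^{-1}$, and
\[
\zeta_E(u)=\frac{(1-u/q)(1-u/t)}{(1-u)(1-u/qt)},\qquad\text{so}\qquad \Omega(z)=\prod_{\alpha\in\Phi_+}\zeta_E(qt\,z^\alpha)^{-1}.
\]
Fix $V=V_\lambda$ and a nontrivial character $\psi$ of $\bF$. For a function $\phi$ on $\Bun_H(\bF)$, put
\[
\mathbf w(\phi)=\frac1{|A_\lambda(\bF)|}\sum_{n\in A_\lambda(\bF)}\phi(\pi(n))\,\psi(f(n)).
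\]
Let $F=\bF(E)$, with ring of ad\`eles $\mathbb A_F$, and let $\varpi$ be a uniformizer at $o$. Then $\mathbf w(\phi)$ is the average of $\phi(n\varpi^\lambda)$ over $N(F)\backslash N(\mathbb A_F)$ against a generic character. This character is unramified everywhere, because the canonical bundle is trivial.

Let $\mathbf e^I_\beta(\cE)$ be the number of $P_I$-reductions of $\cE$ of degree $\beta$. Write $\beta^*=-w_0\beta$.

\begin{lem}\label{lem:eis}
If $I\neq\emptyset$, then $\mathbf w(\mathbf e^I_\beta)=0$. For $I=\emptyset$,
\[
\mathbf w(\mathbf e^\emptyset_\beta)=(qt)^{\hgt\lambda+\hgt\beta}\,\CT\big[\chi_V(z^{-1})\,z^{\beta^*}\,\Omega(z)\big].
\]
\end{lem}

\begin{proof}
The function $\mathbf e^I_\beta$ is a sum over $P_I(F)\backslash H(F)$ of translates of a function that is left invariant under the ad\`elic root subgroups of $P_I$. Unfold the average along the Bruhat decomposition. The term of $w$ vanishes if $w^{-1}P_Iw$ contains a simple root subgroup. If it contains none, then $w=w_0$ and $I=\emptyset$.

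For $I=\emptyset$, the sum $\sum_\beta(qt)^{-\hgt\beta}z^{-\beta}\mathbf e_\beta^\emptyset$ is the unramified Borel Eisenstein series. The term of $w_0$ is a product of local Whittaker integrals. By the Casselman--Shalika formula \cite{CS}, the factor at a place of degree $d$ is $\prod_\alpha(1-(qt\,z^\alpha)^d)$, multiplied at $o$ by $(qt)^{\hgt\lambda}\chi_V(z)$. The product over all places is $(qt)^{\hgt\lambda}\chi_V(z)\Omega(z)$. Take the coefficient of $z^{-\beta}$ and apply $-w_0$, which preserves $\Omega$.
\end{proof}

\subsection{The virtual characters}
Put $e=\hgt\lambda-\dim A_\lambda$.

\begin{prop}\label{prop:classes}
As virtual representations of $\Gamma$, with polynomials evaluated at $U$,
\[
[\bH(X_\lambda)]=(-1)^r(qt)^{e+\hgt\mu_\lambda}\,m_V^+ .
\]
If $\lambda\in Q$, then also
\[
[\bH(\widetilde X_\lambda)]=(qt)^e\,\CT[\chi_V(z^{-1})\Omega(z)],\qquad [\bH(\widetilde X_\lambda)^{\sgn}]=(qt)^e\,m_V .
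\]
\end{prop}

\begin{proof}
The varieties $X_\lambda$ and $X^I_\lambda$ spread out over an open subscheme of $\operatorname{Spec}\mathbb Z[\tau]$. By the Chebotarev density theorem it suffices to compare Frobenius traces. For such a variety $Y$, the $\mathbb G_m$-action shows that all nonzero fibers of $f$ have the same number of points. So the trace on $\bH(Y)$ is
\[
\#f^{-1}(0)-\#f^{-1}(1)=\sum_{y\in Y(\bF)}\psi(f(y)).
\]
This equals $(qt)^{-\dim A_\lambda}\mathbf w(\phi)$, where $\phi$ is the indicator function $\mathbf 1_{\sst}$ for $Y=X_\lambda$. For $Y=X^I_\lambda$, it is the function $\phi_I$ counting the points of $\Bun_I^{0,\sst}$ over a given bundle.

Uniqueness of the canonical reduction, inverted by Langlands' combinatorial lemma (see \cite[\S6]{Arthur} and \cite{LR}), gives
\[
\mathbf 1_{\sst}=\sum_{J\subset[r]}(-1)^{r-|J|}\sum_{\beta}\mathbf e^J_\beta ,\qquad
\phi_I=\sum_{J\subset I}(-1)^{|I|-|J|}\sum_\beta \mathbf e^J_\beta .
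\]
In the first formula, $\beta$ satisfies $c_i>0$ for $i\notin J$. The second formula is the first one applied to the Levi factor of $P_I$. There $\beta$ satisfies $c_i>0$ for $i\in I\setminus J$ and $c_i=0$ for $i\notin I$. The sums are finite at each bundle.

By Lemma~\ref{lem:eis}, only $J=\emptyset$ contributes to $\mathbf w$, and only the $\beta$ with $\beta^*\in\lambda+Q$. For $\mathbf 1_{\sst}$, the weight $\beta^*$ therefore runs over $\mu_\lambda+Q_+$. Summing the geometric series in the $qt\,z^{\alpha_i}$ gives the first formula of the proposition. The second is the case $\phi_\emptyset=\mathbf e^\emptyset_0$. Finally,
\[
\sum_I(-1)^{|I|}\mathbf w(\phi_I)=\sum_{\beta\in Q_+}\mathbf w(\mathbf e^\emptyset_\beta)=(qt)^{\hgt\lambda}m_V,
\]
and \eqref{eq:solomon} gives the third.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}(a)]
By Corollary~\ref{cor:conc} and \eqref{eq:compare}, $\bH(X_\lambda)$ lies in one degree. By Proposition~\ref{prop:classes}, its class is a Tate twist of $\pm m_V^+(U)$. Since $m_V^+(1,1)\ge0$ by \eqref{eq:t=1}, the sign is positive.
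\end{proof}

\section{Commuting pairs}\label{sec:pairs}

\subsection{Two actions of the Weyl group}
The first homology of $\Lambda\otimes\mathrm{Pic}^0E$ is $\Lambda\otimes U$, and we identify $R$ with its symmetric algebra. By exponentiation, a finite-dimensional $R$-module $M$ supported at the origin defines a unipotent local system $\cL_M$. All modules $M$ below are of this kind.

\begin{lem}\label{lem:tor}
Up to a fixed shift, $\bL(\Eis\,\cL_M)\cong\cR\otimes_R^LM$ as complexes of $G$-equivariant $\bC[\fg^2]$-modules, naturally in $M$. Consequently $\Wh_\lambda(\Eis\,\cL_M)\cong\cR_{V_\lambda}\otimes^L_RM$.
\end{lem}

\begin{proof}
The de Rham algebra of $E$ is quasi-isomorphic to the exterior algebra $H^*(E)$. Let $G'$ be one of $G$, $B_G$, $T_G$. The formal completion of $\LS_{G'}$ along the unipotent local systems is therefore the completion, along the nilpotent pairs, of the derived stack
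\[
\{(x,y)\in(\mathrm{Lie}\,G')^2:[x,y]=0\}/G'.
\]
This identification is functorial in $G'$; see \cite[\S1.4]{AGKRRV} for the Tannakian description of these completions.

For $G'=T_G$ the equation is zero, and the classical truncation is $\ft^2/T_G$. The transform $\bL_T(\cL_M)$ is the module $M$, with trivial $T_G$-action, pushed forward from this truncation. The base change of $\mathrm{pr}$ to the truncation is the stack of pairs in $\fb$ with $[x,y]=0$ imposed in $[\fb,\fb]$. The first claim now follows from Theorem~\ref{thm:GLC}(b), Theorem~\ref{thm:Ginz}(c) and the projection formula. The second follows from Theorem~\ref{thm:GLC}(a).
\end{proof}

By the Artin--Rees lemma, the systems $\Tor_i^R(\cR,R/\fm^n)$ are pro-zero for $i>0$. So for each $M$ there is a surjection $M'\to M$ inducing zero on $\Tor_i^R(\cR,-)$. This gives the following principle, which also holds for $\cR_V$.
\begin{equation}\label{eq:universal}
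\text{A morphism into the $\delta$-functor $\Tor^R_*(\cR,-)$ is determined by its degree zero part.}
\end{equation}

\begin{prop}\label{prop:sign}
On $\Tor_*^R(\cR,\bC)$, the Springer action of $W$ is the natural action twisted by $\sgn$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:tor}, the Springer isomorphisms give isomorphisms of $\delta$-functors $\Tor^R_*(\cR,M)\cong\Tor^R_*(\cR,w_*M)$. So does the natural action of $w$ on $\cR$. Their ratio is an automorphism of $\Tor^R_*(\cR,-)$ which is $G$-equivariant and $\bC[\fg^2]$-linear.

Taking $M=R/\fm^n$, we get a $G$-invariant element of the $\fm$-adic completion of $\mathrm{End}_{\bC[\fg^2]\otimes R}(\cR)$. This endomorphism ring is $\cR$, because $\cR$ is the normalization of the image of $\bC[\fg^2]\otimes R$. Since $\cR^G=R$, the element is a unit $u_w$ of the completion $\widehat R$. By \eqref{eq:universal}, the ratio is multiplication by $u_w$ in every degree.

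For $M=\bC$, the two actions therefore differ by the character $\varepsilon(w)=u_w(0)$. To find it, take $V$ trivial. Then $\Tor_*^R(\cR_V,\bC)=\bC$, and the Springer action on it is $\varepsilon$. By Proposition~\ref{prop:classes}, the sign component has Euler characteristic $\pm m_V(1,1)=\pm1$. Hence $\varepsilon=\sgn$.
\end{proof}

\subsection{Vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:module}(a),(b)]
Let $C_\bullet=\cR\otimes\bigwedge^\bullet(\Lambda\otimes U)$ be the Koszul complex computing $\Tor^R_*(\cR,\bC)$, with its natural $W$-action. Its terms are maximal Cohen--Macaulay modules over $\cR^W$. Its homology is supported over the nilpotent pairs, which have codimension $r$.

By Proposition~\ref{prop:sign}, the summand $C_\bullet^{\sgn}$ corresponds to the Springer-invariant summand $j_!\bC$ of $\Eis\,\bC$. Apply Corollary~\ref{cor:conc} to all $\lambda\in Q$. It shows that $C^{\sgn}_\bullet$ has homology in at most one degree $i_0$. Call this homology module $D$.

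The group $W$ acts trivially on $\bigwedge^{2r}(\Lambda\otimes U)$. So Theorem~\ref{thm:Ginz}(b) identifies the complex $\Hom_{\cR^W}(C^{\sgn}_\bullet,\omega)$ with $C^W_{2r-\bullet}$. Hence
\[
H_i(C^W_\bullet)\cong\Ext^{2r-i_0-i}_{\cR^W}(D,\omega).
\]
The module $\Ext^l(D,\omega)$ vanishes for $l<r$, and its support always has codimension at least $l$. On the other hand, $H_0(C_\bullet^W)=\cA$ has support of codimension exactly $r$. This forces $i_0=r$, and then $H_i(C^W_\bullet)=0$ for $i>0$. We have proved (a).

Since $H_i(C^W_\bullet)=0$ for $i<0$, we also have $\Ext^l(D,\omega)=0$ for $l>r$. So $D$ is Cohen--Macaulay of codimension $r$. Therefore $\cA\cong\Ext^r(D,\omega)$ is Cohen--Macaulay, and its canonical module is $\Ext^r(\cA,\omega)\cong D$.
\end{proof}

\subsection{The bigrading}
Fix $V=V_\lambda$ with $\lambda\in Q$. The space $\Tor^R_*(\cR_V,\bC)$ carries a natural action of $\GL(U)$, which records its bigrading. Through Lemma~\ref{lem:tor} and \eqref{eq:compare}, it also carries the action of $\Gamma$ on $\bH(\widetilde X_\lambda)$. We twist the latter by $(qt)^{-e}$. The shift between the two spaces is even, since both have Euler characteristic $\dim V_0\ne0$.

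\begin{prop}\label{prop:grading}
On the Euler characteristic of each $W$-isotypic part of $\Tor^R_*(\cR_V,\bC)$, the character of $\Gamma$ is the restriction of the character of $\GL(U)$.
\end{prop}

\begin{proof}
Each $\gamma\in\Gamma$ gives isomorphisms $\bH_\lambda(\Eis\,\cL_M)\cong\bH_\lambda(\Eis\,\cL_{\gamma_*M})$. They are natural in $M$ and commute with the Springer isomorphisms. Taking $M=R/\fm^n$, we obtain a semilinear action of $\Gamma$ on the completion $\widehat\cR_V$. By \eqref{eq:universal}, it induces the given action on $\Tor_*^R(\cR_V,\bC)$.

This action extends to the reflexive hull $\widehat R\otimes V_0$ of \eqref{eq:hull}. It therefore preserves the filtration of $\widehat\cR_V$ by degree, which is induced by the $\fm$-adic filtration of the hull. On the associated graded module $\cR_V\subset R\otimes V_0$, the element $\gamma$ acts by $\gamma\otimes\sigma(\gamma)$, for some representation $\sigma$ of $\Gamma$ on $V_0$. This representation commutes with $W$, because $u_w$ acts on the graded module as a scalar. Since $\cR_V$ is stable under $\GL(U)\otimes1$, it is also stable under $1\otimes\sigma(\gamma)$. Passing to the graded module does not change Euler characteristics of $\Tor$. It thus suffices to show that the semisimplification $\sigma^{\sst}$ is trivial.

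Let $\overline\Gamma$ be the Zariski closure of the image of $\Gamma$ in $\GL(U)\times\GL(\sigma^{\sst})$. It is reductive and surjects onto $\GL(U)$. For $(g,s)\in\overline\Gamma$, let $\Xi(g,s)$ be the trace of $g\otimes s$ on the Euler characteristic of $\Tor_*^R(\cR_V,\bC)$. By Proposition~\ref{prop:classes} and Theorem~\ref{thm:Ginz}(d), both $\Xi(g,s)$ and $\Xi(g,1)$ equal $\CT[\chi_V(z^{-1})\Omega(z)]$ evaluated at the eigenvalues of $g$.

Now take $g=\mathrm{diag}(q,1)$. The quotient in \eqref{eq:hull} is killed by a nonzero polynomial in the second set of variables. So it contributes nothing to the Euler characteristic at $t=1$, and $\Xi(g,s)=\mathrm{tr}(s\,|\,V_0)$. Hence $\mathrm{tr}(s)=\dim V_0$ on the preimage in $\overline\Gamma$ of the torus $\{\mathrm{diag}(q,1)\}$.

Applying this to all powers of $s$ shows that this preimage acts by unipotent operators. It is reductive, so it acts trivially. Its conjugates generate $\overline\Gamma$. Therefore $\sigma^{\sst}$ is trivial.
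\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:geom}(b)]
By Proposition~\ref{prop:sign}, $\bH(\widetilde X_\lambda)^{\sgn}$ is a shift of $\Tor_*^R(\cR_V,\bC)^W$. It lies in one degree by Theorem~\ref{thm:module}(a). Proposition~\ref{prop:classes} gives its class, and the sign is again fixed by \eqref{eq:t=1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}(c)]
Combine Propositions~\ref{prop:classes}, \ref{prop:sign} and \ref{prop:grading} with the density of $\Gamma$ in $\GL(U)$. They show that the bigraded Euler characteristics of $\Tor^R_*(\cR_V,\bC)^W$ and $\Tor^R_*(\cR_V,\bC)^{\sgn}$ are $m_V$ and $(-qt)^rm_V^+$, respectively. Here we used $\hgt\mu_\lambda=r$. By part (a), each Euler characteristic has a single term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
If $\lambda\notin Q$, then $m_V=0$. In all other cases, Theorem~\ref{thm:geom} shows that $m_V(U)$ and $m_V^+(U)$ are classes of actual representations of $\Gamma$. Since $\Gamma$ is dense in $\GL(U)$, the representations $s_{a,b}(U)$ are irreducible and pairwise non-isomorphic. So every $s_{a,b}$ occurs with a nonnegative coefficient.
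\end{proof}

\end{document}
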